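# Uniqueness and existence of Donaldson–Scaduto pairs of pants over K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Donaldson–Scaduto conjecture asks for a unique associative submanifold with three prescribed cylindrical ends in $X\times\mathbb R^3$, where $X$ is a hyperkähler K3 surface. Existence and uniqueness of such a pair of pants are known when $X$ is replaced by an ALE space of type $A_2$, which has a circle symmetry. We treat K3 surfaces themselves. For every hyperkähler K3 surface and every admissible choice of ends, we prove that there is at most one pair of pants. We also construct the pair of pants near the locus where two ends become parallel, with no degeneration of the metric. It follows that a generic hyperkähler K3 surface has infinitely many choices of ends for which the pair of pants exists and is unique.

## 1. Introduction

Let $(X,\omega_1,\omega_2,\omega_3)$ be a hyperkähler K3 surface. By a *triple* we mean classes $\alpha_1,\alpha_2,\alpha_3\in H_2(X;\mathbb Z)$ with $\alpha_i^2=-2$ and $\alpha_1+\alpha_2+\alpha_3=0$. Each class has a non-zero period $v_i=(\omega_1\cdot\alpha_i,\omega_2\cdot\alpha_i,\omega_3\cdot\alpha_i)\in\mathbb R^3$. The class $\alpha_i$ is *irreducible* if it is not a sum of two or more $(-2)$-classes whose periods are positive multiples of $v_i$. It is then represented by a unique sphere $\Sigma_i$ that is holomorphic for the complex structure in the direction $v_i$, and $P_i=\Sigma_i\times\mathbb R_+v_i$ is associative in $X\times\mathbb R^3$. We call the triple irreducible if all three classes are.

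Donaldson and Scaduto proposed to build associative submanifolds of K3-fibred $G_2$-manifolds along graphs in the base. At a trivalent vertex their proposal needs the following model.

**Conjecture** (Donaldson–Scaduto [5, Conjecture 1]). *For every irreducible triple there is an associative submanifold of $X\times\mathbb R^3$ with three ends asymptotic to $P_1,P_2,P_3$, and it is unique up to translation.*

The expected solution is a *pair of pants*, that is, a 3-sphere with three points removed. Earlier results concern the local version of the problem.

**Proposition 1** (Habibi Esfahani–Li [7]; Bera–Habibi Esfahani–Li [1]). *If $X$ is replaced by an ALE space of type $A_2$, then the associative pair of pants exists and is unique.*

Both proofs use the circle action of the Gibbons–Hawking ansatz to reach a real Monge–Ampère equation. A K3 surface has no Killing fields, and [1, Remark 2] proposes the local results as a first step towards K3 surfaces near an orbifold limit. Other parts of the Donaldson–Scaduto picture are studied in [3, 11].

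Our first theorem has no hypothesis on the metric.

**Theorem 1** (Uniqueness). *Let $X$ be any hyperkähler K3 surface with any irreducible triple. Up to translation, there is at most one associative submanifold $P\subset X\times\mathbb R^3$ with $b_1(P)=0$ and with three ends asymptotic to translates of $P_1,P_2,P_3$. In particular, there is at most one associative pair of pants with these ends.*

The second theorem gives existence in the interior of the moduli space.

**Theorem 2** (Existence). *Fix a hyperkähler structure on $X$ and a triple such that $\alpha_1,\alpha_2$ are irreducible and $v_1,v_2$ are positively proportional. Consider any sufficiently close hyperkähler structure for which $v_1,v_2$ are linearly independent. Then the triple is irreducible, and there is an embedded associative pair of pants asymptotic to $P_1,P_2,P_3$.*

As the triple varies, the hypothesis of Theorem 2 holds on a dense set. This gives the following.

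**Corollary 1.** *For every $k$, there is an open dense set of hyperkähler K3 surfaces, each having at least $k$ irreducible triples for which the associative pair of pants exists and is unique. A Baire-generic hyperkähler K3 surface has infinitely many such triples.*

**Remark 1.** The number $b_1(P)$ is the dimension of the space of deformations of $P$ with fixed ends [13]. So Theorem 1 says that there is at most one rigid solution. We do not exclude solutions that move in families, and we do not prove existence for every triple.

**Remark 2.** The proof of Theorem 1 builds on the Thomas–Yau uniqueness argument [16], extended by Imagi [8]. That argument assumes that the two Lagrangians are Hamiltonian isotopic, or isomorphic in the Fukaya category. We know only that their ends agree, and we obtain the missing information by translating one of them far away. Holomorphic strips are controlled by the open mapping theorem, as in Biran–Cornea [2].

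For Theorem 2 we join $\Sigma_1\times\mathbb R$ to $\Sigma_2\times\mathbb R$ by a neck of varying size along a half-line. The neck is closed off by one of Joyce's special Lagrangians swept out by paraboloids [10]. The linear theory uses non-concentration and excess decay in the manner of Simon [15]; see also Collins–Li [4].

**Organization.** Section 2 fixes conventions and states the Floer theory we use. Sections 3 and 4 prove Theorems 1 and 2, and are independent of each other. The Appendix proves Corollary 1.

## 2. Preliminaries

**Hyperkähler structure.** We use the following standard facts [5, Sections 3.2 and 4], [9]. Three orthogonal classes of equal positive square, not all orthogonal to one $(-2)$-class, are the periods of a hyperkähler structure. Periods are local coordinates on the moduli space of marked structures, and smooth paths of periods lift to smooth paths of structures. A $(-2)$-class is irreducible exactly when it is represented by a smooth rational curve. This curve persists and varies smoothly under small deformations of the structure.

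For an irreducible triple the $v_i$ span a plane, since otherwise some $-\alpha_i=\alpha_j+\alpha_k$ would be reducible.

**Calabi–Yau and $G_2$-structures.** The $G_2$-form on $X\times\mathbb R^3$ is $\phi=du_1\wedge du_2\wedge du_3-\sum\omega_j\wedge du_j$. Rotate so that $\omega_3\cdot\alpha_i=0$ for all $i$. Identify $\{u_3=0\}$ with $Z=X\times\mathbb C$ by $w=t+iy=u_1-iu_2$, and put
$$\omega=\omega_3+dt\wedge dy,\qquad \Omega=(\omega_1+i\omega_2)\wedge dw,\qquad \zeta_i=(\omega_1+i\omega_2)\cdot\alpha_i .$$
Then $\phi|_Z=-\operatorname{Re}\Omega$. So, up to orientation, the associatives contained in $Z$ are its special Lagrangians, and $P_i=\Sigma_i\times\mathbb R_+\bar\zeta_i$.

The *angle* $\theta$ of an oriented Lagrangian $L$ is defined by $\Omega|_L=e^{i\theta}\mathrm{vol}$. A *grading* is a real-valued lift of $\theta$. The mean curvature is $J\nabla\theta$, and the normal variation $J\nabla h$ changes $\theta$ by $\Delta h=\operatorname{div}\nabla h$.

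**Asymptotically cylindrical submanifolds.** Submanifolds are smooth and properly embedded. An end is asymptotic to a cylinder if it is the graph of a normal field that decays exponentially with all derivatives. For spherical cross-sections, see [1, Lemma 2] for the passage from $C^1$ decay to exponential decay.

**Lemma 1.** *Let $P$ be associative, with three ends asymptotic to $P_i+\tau_i$ for some $\tau_i\in\mathbb R^3$. Then a translate of $P$ is a connected special Lagrangian in $Z$ asymptotic to $P_1,P_2,P_3$.*

*Proof.* The forms $\iota_{\partial/\partial u_j}{*\phi}$ vanish on $P$. Up to sign, they are $d(u_2\omega_3-u_3\omega_2)$ and its cyclic permutations. Stokes' theorem therefore gives $\sum\tau_i\times v_i=0$.

Since $\sum v_i=0$ is the only linear relation among the $v_i$, the $\tau_i$ have the same third component. So the first two of the lines $\tau_i+\mathbb Rv_i$ meet, and we translate their intersection to the origin. The identity then shows that the third line also passes through the origin.

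Now $u_3$ is harmonic on $P$ and tends to zero, so it vanishes, as in [1, Lemma 1]. On a compact component every $u_j$ would be constant, so $\phi$ would vanish there; hence there is no such component. The classes of the ends of any component sum to zero, so one component contains all three ends. ∎

**Floer cohomology.** Suppose graded Lagrangians $K,K'$ of dimension $n$ meet transversally at $x$. In suitable unitary coordinates, $T_xK=\mathbb R^n$ and $T_xK'=\bigoplus e^{i\varphi_j}\mathbb R$ with $\varphi_j\in(0,\pi)$. The degree of $x$ is the integer
$$\deg_{K,K'}x=\frac1\pi\Big(\sum_j\varphi_j+\theta_K(x)-\theta_{K'}(x)\Big).\tag{1}$$
It is additive under products. If $K'$ is the graph of a small $df$ over $K$, it is the Morse index of $f$.

**Proposition 2** (Fukaya–Oh–Ohta–Ono [6, Chapters 3–5]). *Let $W$ be a symplectic 6-manifold with trivialized canonical bundle, and let $J$ be a compatible almost complex structure for which $W$ is tame at infinity. Let $K,K'$ be transverse graded Lagrangian rational homology spheres. The graded vector space with basis $K\cap K'$ over the Novikov field has a differential $\partial$ of degree one with the following properties.*

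1. *Its cohomology $HF^*(K,K')$ is invariant under compactly supported Hamiltonian isotopies of $K'$.*
2. *The coefficient of $x'$ in $\partial x$ vanishes unless there is a chain of finite-energy $J$-holomorphic strips from $x$ to $x'$.*

Here a strip is a map $\mathbb R\times[0,1]\to W$ that sends the lower edge to $K$ and the upper edge to $K'$. It goes from its limit at $-\infty$ to its limit at $+\infty$. The bounding cochains needed in [6] exist and are unique up to equivalence, because $H^2$ and $H^1$ vanish rationally.

## 3. Proof of Theorem 1

Let $\psi_i=\arg\bar\zeta_i$. Label the ends and choose the arguments so that
$$\psi_1<\psi_2<\psi_1+\pi<\psi_3<\psi_2+\pi .$$
Along the $i$-th ray we use coordinates $t_i+iy_i=e^{-i\psi_i}w$. We grade the ray by $\psi_i$ and $\Sigma_i$ by $-\psi_i$, so that $P_i$ has grading zero.

The special Lagrangian equation for the two solutions enters through the next lemma.

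**Lemma 2** (No intersections of degree zero). *Let $L\ne L'$ be special Lagrangians asymptotic to $P_1,P_2,P_3$. There are $\delta>0$, a disc $D\subset\mathbb C$ centred at $0$, and graded Lagrangians $N\cong L$ and $N'\cong L'$ such that:*

1. *outside $X\times D$, they consist of the half-cylinders $\Sigma_i\times\{y_i=0\}$ and $\Sigma_i\times\{y_i=\delta\}$ respectively, with grading zero;*
2. *they meet transversally, and $\deg_{N,N'}\ge1$ at every intersection point.*

*Proof.* Since $L$ and $L'$ are connected and distinct, there is a closed ball $B\subset L'\setminus L$. Let $g_0$ be a function on $L'$ that equals $t_i$ on the $i$-th end. Then $\Delta g_0$ has compact support.

Fix a small $\nu>0$. Choose $f$ on $L'$ that is negative outside $B$, equals $-e^{-\nu t_i}$ on the ends, and satisfies $\int f=\int\Delta g_0$. By the Fredholm theory on cylindrical ends [12], there is $g$ with
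$$\Delta g=f,\qquad g=t_i+\mathrm{const}+O(e^{-\nu t_i})\quad\text{on the $i$-th end}.$$
Extend $g$ to $Z$, with bounded derivatives and the same asymptotics near the ends. Let $L'_\delta$ be the image of $L'$ under the flow of $J\nabla g$ for time $\delta$.

The flow of $J\nabla t_i$ is translation in $y_i$, which preserves $\Omega$. Hence $L'_\delta$ is asymptotic to the cylinders $\Sigma_i\times\{y_i=\delta\}$. Its angle is $\delta f+O(\delta^2)$, and the error is $O(\delta^2e^{-\nu t_i})$ on the ends. For small $\delta$, the angle is therefore negative outside the image of $B$, and that image misses $L$.

So $L\cap L'_\delta$ is a compact set on which the angle of $L'_\delta$ is negative. A small compactly supported perturbation makes the intersection transverse and keeps this sign. By (1), all degrees are then positive.

Each end is the graph of an exact, exponentially decaying 1-form over its cylinder. Cutting off the primitives far enough out gives $N$ and $N'$ and creates no new intersections. ∎

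The spheres $\Sigma_1,\Sigma_2$ are holomorphic for different complex structures, so they may meet at many points. For a generic symplectic class we can remove all but one.

**Lemma 3** (One intersection point). *Suppose that $[\omega_3]^\perp\cap H_2(X;\mathbb Z)=\mathbb Z\alpha_1+\mathbb Z\alpha_2$. Then a Hamiltonian isotopy of $(X,\omega_3)$ takes $\Sigma_1$ to a graded sphere $\Sigma_1'$ that meets $\Sigma_2$ transversally in one point. At that point $\deg_{\Sigma_2,\Sigma_1'}=1$.*

*Proof.* Keep $[\omega_3]$ fixed. Vary the components of $[\omega_1],[\omega_2]$ in the negative definite plane $\langle\alpha_1,\alpha_2\rangle$ so that $|\zeta_1|,|\zeta_2|$ stay fixed while $\psi_2-\psi_1$ decreases to zero. The components orthogonal to this plane span a positive plane. We adjust them within it so that the Gram matrix of the three classes stays constant.

The only $(-2)$-classes orthogonal to $[\omega_3]$ are $\pm\alpha_i$, and their periods never vanish along the path. So the path lifts to hyperkähler structures, and $\alpha_1,\alpha_2$ remain irreducible, including at the endpoint.

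At the endpoint the two spheres are distinct curves for one complex structure, and $\alpha_1\cdot\alpha_2=1$. They therefore meet transversally in one point. Their gradings agree, so (1) gives an integer in $(0,2)$, which is $1$.

Moser's theorem makes $\omega_3$ constant along the path. The two families of spheres become Lagrangian isotopies, and these are Hamiltonian because $H^1(S^2)=0$. Composing with the inverse of an ambient Hamiltonian isotopy that moves $\Sigma_2$ proves the lemma. ∎

*Proof of Theorem 1.* Suppose the theorem fails. By Lemma 1 there are special Lagrangians $L\neq L'$ with the same ends and with $b_1=0$. Take $N,N'$ from Lemma 2.

**Step 1** (A generic symplectic class). The lattice $\mathbb Z\alpha_1+\mathbb Z\alpha_2$ has discriminant $3$, so it is primitive. Hence an arbitrarily small deformation of the hyperkähler structure, keeping $\omega_3\cdot\alpha_i=0$, achieves the hypothesis of Lemma 3.

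Deform $N$ smoothly so that its ends are the products of the new spheres with the old rays. The new symplectic form restricts to a small, closed, compactly supported 2-form on $N$. Since $H^2_c(N;\mathbb R)\cong H_1(N;\mathbb R)=0$, this form has a small compactly supported primitive. Extend the primitive to $Z$. Moser's argument then makes $N$ Lagrangian again by a small compactly supported isotopy. Treat $N'$ in the same way.

Next, apply a small Hamiltonian diffeomorphism of $X$ to all of $N'$. Choose it so that the cross-section of the third end becomes the graph over $\Sigma_3$ of the differential of a Morse function with two critical points. All these changes are small, so property (2) of Lemma 2 persists. Gradings are carried along continuously, and we enlarge $D$ if necessary.

**Step 2** (Bending the ends). Let $v=\lambda(e^{i\psi_2}-e^{i\psi_1})$ with $\lambda$ large. Then $y_1(v)>0$, $y_2(v)>0$ and $y_3(v)<-\delta$. The six open cones spanned by $e^{i\psi_j}$ and $-e^{i\psi_k}$, for $j\ne k$, are disjoint. So the projections of $N$ and $N'+v$ to $\mathbb C$ meet at exactly one point, where the second end of $N$ crosses the first end of $N'+v$.

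Choose $T_0\gg|v|$ and a small $\eta>0$. For $t_i\geq T_0$, replace the line $y_i=\delta$ under the $i$-th end of $N'$ by a curve $y_i=k_i(t_i)$ with $|k_i|\le\eta t_i$, where:

- $k_1,k_2\geq\delta$, and they are eventually equal to $\eta t_1$ and $\eta t_2$;
- $k_3\leq\delta$, it is eventually equal to $-\eta t_3$, and it has exactly one zero, which is transverse.

We keep the name $N'$. The projections of $N$ and $N'+v$ still meet at just one point. The manifolds $N$ and $N'$ themselves gain two intersection points, over the point $w_0$ where $k_3=0$. A primitive of $k_3$ has a maximum there, so these two points have degrees $1$ and $3$. Call the first one $x$.

By Lemma 3, there is a Hamiltonian isotopy of $X$ that takes the cross-section of the first end of $N'$ to $\Sigma_1'$. Add to its Hamiltonian the linear function on $\mathbb C$ that generates translation by $v$. Multiply the sum by $\chi(|w|/\Lambda)$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Let $\Psi$ be the time-one map.

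For large $\Lambda$, this is the product of the two isotopies on $|w|\le\Lambda/2$, and it moves $w$ by an amount bounded independently of $\Lambda$. Points of $N'$ with $|w|\ge\Lambda/2$ project at distance at least $\Lambda/C$ from the projection of $N$. Therefore $N\cap\Psi(N')$ is a single transverse point.

In the factor $X$ this point has degree $1$, by Lemma 3. In the factor $\mathbb C$, formula (1) has $\varphi=\pi-(\psi_2-\psi_1)$ and gradings $\psi_2,\psi_1$, so it also gives $1$. The point thus has degree $2$.

**Step 3** (Closing the ends). Truncate at $|w|=3\Lambda$. Extend the trivial fibration over this disc to a symplectic Lefschetz fibration $\pi:W\to\mathbb C$ with six critical values outside the disc. Join them by disjoint arcs to the six truncated ends, and take the cross-sections of the ends as vanishing cycles.

This is the construction of [14, Section 1.2]. It modifies the product only near each vanishing sphere, so it applies to the closed fibre $X$. We make the fibration flat at infinity, and add a large multiple of a non-negative 2-form from the base, supported outside the disc. Then $W$ is symplectic, and it has a compatible $J$, tame at infinity, for which $\pi$ is holomorphic. Up to homotopy $W$ is $X$ with six 3-cells attached, so the trivialization of the canonical bundle extends.

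Adding the thimbles to $N$ and $N'$ gives closed graded Lagrangians $K$ and $K'$, with no new intersections. They are rational homology spheres, since $b_1(N)=b_1(N')=0$. By Step 2 and Proposition 2,
$$HF^1(K,K')=HF^1(K,\Psi(K'))=0.\tag{2}$$

**Step 4** ($x$ is a cocycle). The set $\pi(K\cup K')$ lies in the union of $D$ and six arcs, which cross outside $D$ only at $w_0$. Of the four quadrants at $w_0$, three lie in the unbounded component of the complement. The remaining one is $Q=\{0<y_3<k_3(t_3)\}$.

Let $u$ be a holomorphic strip that starts over $w_0$, and suppose that $\pi\circ u$ is not constant. The image of $\pi\circ u$ meets each component of the complement in a set that is both open and closed. The image is bounded, so it misses the unbounded component. Hence $\pi\circ u$ takes values in $\overline Q$ near $-\infty$.

Near $-\infty$ we thus have $y_3\ge0$, with equality on the lower edge. By the Cauchy–Riemann equations, $t_3$ is non-decreasing along that edge. But $t_3\le t_3(w_0)$ in $\overline Q$, and $t_3\to t_3(w_0)$ at $-\infty$. So $\pi\circ u$ is constant on a boundary interval, and hence constant. This is a contradiction.

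Thus every chain of strips starting at $x$ stays over $w_0$, where there is no generator of degree $2$. So $\partial x=0$. There are no generators of degree $0$ at all, so $x$ is non-zero in $HF^1(K,K')$. This contradicts (2). ∎

## 4. Proof of Theorem 2

We join $\Sigma_1\times\mathbb R$ and $\Sigma_2\times\mathbb R$ along a half-line and then correct the angle. The size of the neck varies along the half-line. It is determined by a non-local equation, which we solve first. The remaining error is then smaller than the natural scale by a power of the gluing parameter.

**Set-up.** Rotate the hyperkähler structure so that
$$\omega_3\cdot\alpha_1=\omega_3\cdot\alpha_2=0,\qquad\zeta_1+\zeta_2>0,\qquad\operatorname{Im}\zeta_1=2\pi\varepsilon>0 .$$
Then $\varepsilon\to0$ as we approach the given structure, and all other data stay in a precompact family. The Lagrangian spheres $\Sigma_1,\Sigma_2$ have constant angles $\theta_i=O(\varepsilon)$. They meet transversally at a single point $o$, because they do so in the limit. In this section $i\in\{1,2\}$, and the upper sign always refers to $i=1$.

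Two transverse special Lagrangian planes of angle zero in $\mathbb C^2$ are $SU(2)$-equivalent to $\{p=0\}$ and $\{q=0\}$, where
$$z_1=e^{-i\varphi/2}q_1+e^{i\varphi/2}p_1,\qquad z_2=e^{i\varphi/2}q_2-e^{-i\varphi/2}p_2,\qquad 0<\varphi<\pi .$$
The symplectic form is $\sigma\sum dq_j\wedge dp_j$, with $\sigma=\sin\varphi$. Choose a chart $(q,p)$ at $o$ in which $\omega_3$ has this form, $\Sigma_1=\{p=0\}$, $\Sigma_2=\{q=0\}$, and the Calabi–Yau structure at $o$ is within $O(\varepsilon)$ of the flat one. The constant $\sigma$ is bounded below. After rescaling $X$, the chart contains the ball of radius $2$.

Extend the chart to Weinstein neighbourhoods of both spheres, with fibre coordinates $\sigma p$ and $-\sigma q$. A function $u$ on $\Sigma_i\times\mathbb R$ then has a Lagrangian graph, on which $y=\partial_tu$.

Write $x$ for the coordinate $q$ on $\Sigma_1$, or $p$ on $\Sigma_2$. Change the metric of $\Sigma_i$ by $O(\varepsilon)$ so that it equals $|dx|^2$ at $o$. After composing the chart with cotangent lifts, $x$ is a normal coordinate for this metric. If $V_i$ is its area, then $\theta_i=\pm2\pi\varepsilon/V_i+O(\varepsilon^2)$.

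For a constant $\kappa\in(0,1/20)$, to be fixed in Lemma 5, put
$$\ell=\log(1/\varepsilon),\qquad S=\varepsilon^\kappa,\qquad T=\ell^2,\qquad c_0=2\pi(V_1^{-1}+V_2^{-1}),\qquad\mu=\sqrt{c_0/\ell}.$$
We always assume that $\varepsilon$ is sufficiently small. We write $f\lesssim B$, or $f=O_*(B)$, if $|f|\le C\ell^CB$ with $C$ independent of $\varepsilon$.

We use interpolation in the following form. Suppose that, on balls rescaled to unit size, a function is $O_*(B)$ in every $C^k$ and is $O_*(S^{1/2}B)$ in $C^0$. Then it is $O_*(S^{1/3}B)$ in every $C^k$.

**The neck.** Let $\rho>0$. Let $A,g$ be smooth functions of $t$ such that $A=2\sigma\rho t$ and $g$ is affine for $t\le S/2$, and such that $A>0$ for $t>0$. Using parameters $s\in\mathbb R$ and $\xi\in\mathbb R^2$, define $\mathcal N\subset\mathbb C^3$ by
$$q=e^s\xi,\qquad p=e^{-s}\xi,\qquad \sigma|\xi|^2=A(t)+2\sigma\rho^2\cosh2s,\qquad y=A'(t)s+g'(t).\tag{3}$$

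**Lemma 4** (The neck). *The set $\mathcal N$ is an embedded Lagrangian. Its half $\pm s>0$ is the graph of $dH_i$, where*
$$H_i=g\pm\Big(A\big(|s|+\tfrac12\big)+\sigma\rho^2e^{2|s|}\Big),\qquad \rho e^{2|s|}=\sqrt{\tau^2+|x|^2-\rho^2}-\tau,\qquad\tau=\frac{A}{2\sigma\rho}.\tag{4}$$
*With $\psi=\arg\xi$, the flat form $\Omega_0=dz_1\wedge dz_2\wedge dw$ satisfies*
$$\operatorname{Im}\Omega_0|_{\mathcal N}=\Big(4\sigma\rho^2-\frac{A'^2}{\sigma}\Big)\sinh2s\;ds\wedge d\psi\wedge dt+(A''s+g'')\operatorname{Re}(dz_1\wedge dz_2)\wedge dt.\tag{5}$$

In particular $\mathcal N$ is special Lagrangian for $t\le S/2$. There it is one of the examples of [10].

*Proof.* Where $\xi\ne0$, the parameters are smooth functions of $(q,p)$. Where $\xi=0$ we have $t<0$, and they are smooth functions of $(q,y)$. So $\mathcal N$ is embedded. On it,
$$\sigma p\cdot dq+y\,dt=d\big(\tfrac12\sigma|\xi|^2+As+\sigma\rho^2\sinh2s+g\big).$$
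This shows that $\mathcal N$ is Lagrangian and gives $H_1$. Then $H_2=H_1-\sigma p\cdot q$. The formula for $e^{2|s|}$ comes from solving $|x|^2=e^{2|s|}|\xi|^2$.

We have $z_j=w_j\xi_j$, with $w_1=2\cosh(s-i\varphi/2)$ and $w_2=2\sinh(s+i\varphi/2)$. These functions satisfy $w_1'=\bar w_2$, $w_2'=\bar w_1$ and $w_1w_2=2\sinh2s+2i\sigma$. Hence
$$dz_1\wedge dz_2=(2\sinh2s+2i\sigma)\,d\xi_1\wedge d\xi_2+ds\wedge(\text{a real 1-form}).$$
Substituting $d\xi_1\wedge d\xi_2=\big(\frac{A'}{2\sigma}dt+2\rho^2\sinh2s\,ds\big)\wedge d\psi$ gives (5). ∎

**The size of the neck.** Let $G_i$ be the exponentially decaying solution on $\Sigma_i\times\mathbb R$ of
$$\Delta G_i=2\pi(\delta_o-V_i^{-1})\,\delta_0(t).$$
Put $D=(|x|^2+t^2)^{1/2}$. By the Hadamard expansion, $G_i=-1/(2D)+\tilde G_i$ near $(o,0)$, where $\tilde G_i$ is Lipschitz and $|\nabla_x^2\tilde G_i|\le C/D$. Also $\int G_i\,dt=\log|x|+\mathrm{const}+O(|x|)$.

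Let $*$ denote convolution in $t$. Fix points $x_i$ with $|x_i|=S^2$, and define
$$B_if(t)=(G_i*f)(x_i,t)-f(t)\log|x_i| .$$
This is convolution with a measure of total variation at most $C\kappa\ell$. The same bound holds after weighting the measure by a small fixed exponential. If $\|f\|_{C^{1/2}(\mathbb R)}\le1$, then
$$G_i*f=f\log|x|+B_if+O(S)\qquad\text{for }S^2/4\le|x|\le4S^2 .\tag{6}$$
Indeed, $G_i*f-f\int G_i\,dt$ has $x$-gradient $O(|x|^{-1/2})$. Formula (6) also holds at times $t\geq S$ for the step function $\mathbf 1=\mathbf 1_{t>0}$, because there $\nabla_x\int_t^\infty G_i=O(1+|x|/t^2)=O(1)$.

Below, $[\,\cdot\,]$ is the $C^{1/2}$ seminorm over pairs of points at distance at most one.

**Lemma 5** (The reduced equation). *For small $\kappa$, there are a Lipschitz function $a$ on $\mathbb R$, vanishing for $t\le0$, and a function $M$ with $M''=a-\varepsilon$, with the following properties.*

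1. *On $t\ge0$ we have $|a'-\varepsilon\mu e^{-\mu t}|\le\frac1{10}\varepsilon\mu e^{-\mu t/2}$ and $[a']\le\varepsilon\mu$. Both $a-\varepsilon$ and $M'$ are $O_*(\varepsilon e^{-\mu t/2})$ there, and $c_0M'(0)\ge\varepsilon\ell\mu/2$.*
2. *On $t\ge S$, the function*
$$\gamma=\pm\Big(B_ia'+\tfrac12a'\log(a/\sigma)+2\pi M'/V_i\Big)$$
*is the same for $i=1$ and $i=2$. It satisfies $\gamma\lesssim\varepsilon e^{-\mu t/2}$ and $[\gamma]\lesssim\varepsilon$.*

*Proof.* In this proof, constants do not depend on $\kappa$. Let $\mathcal C$ be the set of $u\in C^1[0,\infty)$ with
$$u(0)=0,\qquad|u'-\mu e^{-\mu t}|\le\tfrac1{10}\mu e^{-\mu t/2},\qquad[u']\le\mu .$$
It is convex, and compact in $C^1_{\rm loc}$. Its elements are comparable to $\min(\mu t,1)$. Extend them by zero to $t<0$, and for $t\ge S$ put
$$\nu_i=B_iu'+\tfrac12u'\log(u/\sigma).$$

**Step 1** (Bounds on $\nu_i$). We claim that
$$|\nu_i|\le C\kappa\ell\mu e^{-\mu t/2},\qquad[\nu_i]\le C\kappa\ell\mu.\tag{7}$$
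The first bound follows from the bound on $B_i$, since $|\log(u/\sigma)|\le C\kappa\ell$ for $t\ge S$.

For the second, write $u'=u'(0)\mathbf 1+b$. Then $[b]\le\mu$ on $\mathbb R$, and $|b|\le C\mu\min(t_+^{1/2},1)$. Translation invariance gives $[B_ib]\le C\kappa\ell\mu$. Since $|u'/u|\le C/t$, we also have $[b\log(u/\sigma)]\le C\kappa\ell\mu$.

The remaining term is $u'(0)\big(B_i\mathbf 1+\frac12\log(u/\sigma)\big)$. For $S\le t\le1$,
$$(B_i\mathbf 1)'=G_i(x_i,t)=-\frac1{2t}+O(1),\qquad\frac{u'}{u}=\frac1t+O(t^{-1/2}).$$
Both quantities are bounded for $t\geq1$. The terms in $1/t$ cancel, so the remaining term has seminorm $O(\mu)$. This proves (7).

**Step 2** (The fixed point). Put $n=(\nu_1+\nu_2)/\ell$ for $t\ge S$, and $n=n(S)$ on $[0,S]$. Define
$$k(t)=\mu e^{-\mu t}-\frac\mu2\int_0^\infty\big(e^{-\mu|t-t'|}+e^{-\mu(t+t')}\big)n(t')\,dt',\qquad\tilde u(t)=\int_0^t(k+n).$$
Then $k''=\mu^2(k+n)$ and $k'(0)=-\mu^2$, so $k'=\mu^2(\tilde u-1)$. By (7),
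$$|k-\mu e^{-\mu t}|+|n|\le C\kappa\mu e^{-\mu t/2},\qquad|k'|\le C\mu^2e^{-\mu t/2},\qquad[\tilde u']\le C\kappa\mu+C\mu^2 .$$
So for small $\kappa$, the map $u\mapsto\tilde u$ sends $\mathcal C$ continuously to itself. By Schauder's theorem it has a fixed point $u$.

Set $a=\varepsilon u$ and $M'=\varepsilon\ell k/c_0$ on $t\geq 0$, and continue $M$ to $t<0$ by $M''=-\varepsilon$. For $t\geq S$, the equation $u'=k+n$ reads
$$(B_1+B_2)a'+a'\log(a/\sigma)+c_0M'=0 .$$
This says that the two expressions for $\gamma$ agree. The stated estimates follow from those above. ∎

We now fix $\kappa$. Define $\rho$ by $a'(0+)=2\sigma\rho$. Then $\rho$ is comparable to $\varepsilon\mu$, so $\rho\lesssim\varepsilon\lesssim\rho$. Away from the neck we use the potentials
$$h_i=\pm\big(G_i*a+2\pi M/V_i\big).$$
Off the half-line $\{o\}\times[0,\infty)$ they satisfy $\Delta h_i=\mp2\pi\varepsilon/V_i$. Choose the additive constant in $M$ so that $h_1(o,0)=h_2(o,0)$, and call this value $h_*$.

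For the neck, take the functions equal to $a'$ and $\gamma$ on $t>S$, and to the constants $2\sigma\rho$ and $\gamma(S)$ on $t\le S$. Mollify them at scale $S/2$ to get $A'$ and $g'$, and set $A(0)=0$, $g(0)=h_*$. For $0<t\le3T$, with $\gamma=\gamma(S)$ on $t\leq S$, we have
$$A'-a',\ \ g'-\gamma\ \lesssim\varepsilon S^{1/2},\qquad A/a-1\lesssim S^{1/2},\qquad A^{(k+1)},\ g^{(k+1)}\lesssim\varepsilon S^{-k}.\tag{8}$$

Write $|z|$ for the distance from $o$ in $X$, and $t_-=\max(-t,0)$. The weights
$$r=\min\Big(1,\sqrt{|z|^2+t_-^2+\rho^2}\Big),\qquad R=\min\Big(1,\sqrt{|z|^2+t^2+\rho^2}\Big)$$
measure the distance to the half-line and to its tip.

**Lemma 6** (Matching). *There are $b_i\in\mathbb R^2$ with $|b_i|\le C\rho$ and the following property. Let $\Phi$ be $b_1\cdot q+b_2\cdot p$ times a fixed cutoff on $X\times\mathbb R_t$ that equals $1$ near $(o,0)$. Let $\Phi_i$ be its restriction to $\Sigma_i\times\mathbb R$, and put $m_i=h_i-\Phi_i-H_i$. Then on $\{S^2\le r\le2S^2,\ t\le2T\}$, for every $k$,*
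$$r^k\nabla^km_i\lesssim\varepsilon S^{1/3}R,\qquad r^k\nabla^k\partial_tm_i\lesssim\varepsilon S^{1/3}.$$

*Proof.* **Step 1** (Near the tip). Consider points with $D\le1/2$ and with either $t\le0$ or $|x|\ge S^2/4$. We claim that there are constants $e_i\lesssim\varepsilon$ and $b_i=O(\rho)$ such that
$$\partial_th_i=e_i\pm\sigma\rho\log\frac{D-t}\rho+O_*(\varepsilon D^{1/2}),\tag{9}$$
$$h_i=h_*+b_i\cdot x+e_it\pm\sigma\rho\Big(t\log\frac{D-t}\rho+D\Big)+O_*(\varepsilon D^{3/2}).\tag{10}$$

Write $a'=2\sigma\rho\mathbf 1+f$, so that $|f|\le C\varepsilon t_+^{1/2}$. Integrating $G_i$ in $t$ shows that $G_i*\mathbf 1-\frac12\log(D-t)$ is Lipschitz. Next consider $(G_i*f)(x,t)-(G_i*f)(o,0)$. Sources at $t'\le2D$ contribute $O_*(\varepsilon D^{1/2})$. For $t'\ge2D$ the two kernels differ by $O(D/t'^2)$, which gives the same bound. As $M''=O(\varepsilon)$, this proves (9).

At $t=0$ we have
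$$h_i(x,0)-h_*=\pm\int_0^\infty\big(G_i(x,-t')-G_i(o,-t')\big)a(t')\,dt'.$$
Since $a\le C\rho t'$, the term $\tilde G_i$ and the range $t'\ge1$ contribute a $C^{1,1}$ function of $x$ with norm $O(\rho)$. Let $b_i$ be its gradient at $o$. On $t'\leq1$ we have $a=2\sigma\rho t'+O(\varepsilon t'^{3/2})$, so the singular part of the kernel contributes $\pm\sigma\rho|x|+O(\varepsilon|x|^{3/2})$. This is (10) at $t=0$. Integrating (9) in $t$ gives (10) in general.

**Step 2** (Along the half-line). We work on the larger shell $\{S^2/2\le r\le3S^2,\ t\le 3T\}$. For $t\ge S$, formula (6) and Lemma 5 give
$$\partial_th_i=\gamma\pm\tfrac12a'\log(\sigma|x|^2/a)+O(\varepsilon S).$$
Comparing this with (9) at $t=S$ gives $e_i=\gamma(S)+O_*(\varepsilon S^{1/2})$ for both $i$.

On the neck, $\partial_tH_i=A's+g'$. By (4) and (8), up to an error $O_*(S^{1/2})$,
$$2|s|=\log\frac{D-t}{\rho}\quad\text{for }t\le S,\qquad 2|s|=\log\frac{\sigma|x|^2}{a}\quad\text{for }t\ge S.$$
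Also $\partial_t\Phi_i=O(\rho S^2)$. Hence $\partial_tm_i\lesssim\varepsilon S^{1/2}$ on the whole shell. For $t\le0$, (4) and (10) give $m_i\lesssim\varepsilon S^{1/2}R$. Integration in $t$ extends this bound to $t>0$.

**Step 3** (Derivatives). On $\{r\ge S^2/2,\ |t|\le 3T\}$ we have $h_i-h_*\lesssim\varepsilon R$ and $\partial_th_i\lesssim\varepsilon$. Since $\Delta h_i$ is constant, interior estimates give the same bounds for all derivatives scaled by $r$. For $H_i$ the corresponding bounds follow from (4) and (8). Interpolation finishes the proof. ∎

**The approximate solution.** Take $\mathcal N$ where $r\le S^2$. Continue it by the graphs of $d(h_i-\Phi_i-\chi m_i)$. Here $\chi$ is a cutoff at scale $S^2$ that equals $1$ near $\{r\le S^2\}$, vanishes for $r\ge2S^2$, and is independent of $t$ for $t\ge S^2$.

Then apply the time-one flow of $J\nabla\Phi$, which restores the terms $\Phi_i$. This map preserves $t$ and is $O(\rho)$-close to the identity. Near the tip it is a translation in $(q,p)$. It changes $r$ and $R$ by bounded factors.

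In the proof of the next lemma we modify the ends, and we call the result $L_0$. Put $c=\kappa/4$ and $\delta=c/10$.

**Lemma 7** (The approximate solution). *The submanifold $L_0$ is a Lagrangian pair of pants on which $r^2\ge\rho R/C$. It has the following properties.*

1. *It has uniformly bounded geometry at scale $r$. Two points whose intrinsic distance is at least a fixed multiple of $r$ have ambient distance at least $\rho R/(Cr)$.*
2. *For $|t|\ge T+2$ it consists of three special Lagrangian cylinders. Their cross-sections are $\Sigma_1$, $\Sigma_2$ and a sphere in the class $\alpha_1+\alpha_2$. Each has first eigenvalue at least $1/(C\ell^2)$.*
3. *Its angle $\theta$ and the function $y$ satisfy*
$$r^k|\nabla^k\theta|\le C_k\varepsilon^{1+c}R/r^2,\qquad\nabla y\lesssim\varepsilon/r,\qquad|\Delta y|\le\varepsilon^{1+c}/r^2 .$$
*Moreover $y\lesssim\varepsilon$ for $|t|\le3T$.*
4. *Let $\varepsilon\to0$, with $\Lambda\le\varepsilon^\delta$ and $\Lambda/\rho\to\infty$. Away from $\{z=0\}$, the region $\{R\le\Lambda\}$, rescaled by $\Lambda^{-1}$, converges smoothly to two flat unit balls with the $t$-axis removed. The function $(y-g'(0))/(\sigma\rho\log(\Lambda/\rho))$ is bounded on the whole region. It converges to $+1$ on one ball and to $-1$ on the other.*

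*Proof.* **Step 1** (Geometry of the neck). By (3), $r^2$ is comparable to $(|\xi|^2+\rho^2\cosh2s)\cosh2s$ on the neck. For $t\le1$, this is comparable to $\rho R\cosh2s$. For $t\ge 1$, it is comparable to $A\cosh2s$.

Where $|s|$ is bounded, the pieces rescaled by $r^{-1}$ form a precompact family. Their limits as $|\xi|/\rho\to\infty$ are products of a line with the surface $|\xi|=\mathrm{const}$. Where $|s|$ is large, (4) and (8) give
$$r^{k-2}|\nabla^kH_i|\le C_ke^{-2|s|}+O_*(\varepsilon/S)\qquad(k\ge2),$$
and the last term is absent for $t\le S/2$. Together with Step 3 of Lemma 6, this gives bounded geometry. It also gives the rough bounds
$$r^k\nabla^k\theta\lesssim\varepsilon R/r^2,\qquad r^k\nabla^ky\lesssim\varepsilon\qquad(|t|\le 2T).\tag{11}$$

**Step 2** (Errors on the neck). By (5) and (8), the angle $\theta_0$ for the flat structure vanishes for $t\le S/2$. For $t\ge S/2$ it is $O_*(\varepsilon/S)$, together with its scaled derivatives. Here we use that the volume element is at least $C^{-1}|\xi|^2\cosh2s\,ds\,d\psi\,dt$, and that $|\xi|^2\ge\rho S/C$.

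Pull back the true structure by the flow of $\Phi$. The difference between its angle and the flat angle is a smooth function on the Lagrangian Grassmann bundle, independent of $y$, with bounded derivatives. Its derivative along the fibres is $O(\varepsilon+|z|)$. It is $O(\varepsilon)$ on the tangent planes of $\Sigma_i\times\mathbb R$.

A point of the neck lies within $O_*(\varepsilon R/r)$ of one of these two sheets, and its tangent plane lies within $O_*(\varepsilon R/r^2)$ of the sheet's. Hence $\theta-\theta_0\lesssim\varepsilon R/r$. Since $r\le CS^2$ on the neck, we get $\theta\lesssim\varepsilon S^2R/r^2$. Interpolation with (11) controls the derivatives.

For the flat metric, $\Delta y=\langle\nabla\theta_0,\nabla t\rangle\lesssim\varepsilon/(Sr)$. At scale $r$, the true metric differs from the flat one by $O_*(r)$. By (11), this changes $\Delta y$ by $O_*(\varepsilon/r)$. The flow of $\Phi$ changes $y$ by a smooth function of size $O(\rho)$, whose Laplacian obeys the same bound. So $\Delta y\lesssim\varepsilon S/r^2$.

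**Step 3** (Errors on the graphs). Expanding to first order about $\Sigma_i\times\mathbb R$ gives
$$\theta=\theta_i+\Delta(h_i-\chi m_i)+O_*(\varepsilon^2S^{-8}),\qquad\Delta y=-\Delta\partial_t(\chi m_i)+O_*(\varepsilon^2S^{-8}).$$
We have $\theta_i+\Delta h_i=O(\varepsilon^2)$, and $R\le CS^2$ wherever $\partial_t\chi\ne0$. By Lemma 6 and Step 2, on all of $|t|\le 2T$,
$$r^k\nabla^k\theta\lesssim\varepsilon S^{1/3}R/r^2,\qquad\Delta y\lesssim\varepsilon S^{1/3}/r^2 .\tag{12}$$

**Step 4** (The ends). On $-T-1\le t\le-T$, cut off $G_i*a$, which is $O(\varepsilon^{10})$ there. On the same interval, change the second derivative of the remaining quadratic function from $\mp2\pi\varepsilon/V_i$ to $-\tan\theta_i$. This is a change of $O(\varepsilon^2)$, and it makes the two negative ends exactly special Lagrangian.

By Lemma 5, all $t$-derivatives of $h_i$, $A$ and $g$ are $O(\varepsilon^{10})$ near $t=T$. Reparametrize these functions so that they are independent of $t$ for $t\ge T+1$. The positive end becomes $\Sigma'\times\mathbb R$, where $\Sigma'$ is a Lagrangian sphere in the class $\alpha_1+\alpha_2$. On it $r^2\ge\varepsilon/C$, and (12) holds.

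Multiply the metric of $\Sigma'$ by a smoothing of $r^{-2}$. The result is a capped cylinder of bounded geometry and length $O(\ell)$. Its first eigenvalue is at least $1/(C\ell^2)$, so its Laplacian on functions of mean zero has an inverse of norm $O_*(1)$ in Hölder spaces. The Dirichlet integral is conformally invariant and $r\le1$, so the original metric satisfies the same eigenvalue bound.

Consider the equation $\omega_2|_{\operatorname{graph}du}=0$ on $\Sigma'$, measured in the conformal metric. Its left side has integral zero, since $\omega_2\cdot(\alpha_1+\alpha_2)=0$. Its value at $u=0$ is $O_*(\varepsilon S^{1/3})$. Its linearization is $d(\cos\theta*du)$, and its quadratic part is bounded by $C\varepsilon^{-1}\|u\|_{C^{2,1/2}}^2$.

The contraction principle gives a solution with $r^k\nabla^ku\lesssim\varepsilon S^{1/3}$. Switch $u$ on by a cutoff over $T+1\le t\le T+2$. These modifications preserve (12), so (2) and (3) hold. The resulting manifold is the end sum of two copies of $S^2\times\mathbb R$, which is a pair of pants.

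**Step 5** (Separation and blow-up). For the distance bound in (1), Step 1 leaves only points on opposite sheets, away from the region where $|s|$ is bounded. If $|z|\ge r/2$, such points are at distance at least $r/C$ in $X$, because $\Sigma_1$ and $\Sigma_2$ meet only at $o$, transversally.

Otherwise $t<0$ and $R\le Cr$, and we compare the values of $y$. On the neck, $y=g'(0)+2\sigma\rho s$. For $r\ge S^2/2$, Lemma 5 gives
$$\partial_th_1-\partial_th_2\ge c_0M'(0)-C\kappa\ell\varepsilon\mu\ge\varepsilon\ell\mu/4,$$
provided $\kappa$ was chosen small enough. The terms $\partial_t(\chi m_i)$ and $\partial_t\Phi_i$ are $O(\rho)$. In both cases the values of $y$ differ by at least $\rho/C$.

Finally, suppose $R\le\varepsilon^\delta$. By (3), (8) and (9), up to an error $o(\rho)$, the function $y-g'(0)$ equals $2\sigma\rho s$ on the neck and $\pm\sigma\rho\log((D-t)/\rho)$ elsewhere. Together with Step 1, this gives (4). ∎

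**The linear theory.** We first show that solutions of the Poisson equation on $L_0$ cannot concentrate on the neck.

**Lemma 8** (Barriers). *There are $r_0>0$ and $C$, independent of $\varepsilon$, such that the following hold on $L_0$.*

1. *On a slab $U=\{|t-t_0|\le T'\}$ with $T'\le3T$,*
$$\sup_U|h|\le\sup_{\partial U}|h|+CT^2\sup_Ur^{2-\delta}|\Delta h|.$$
2. *Let $U=\{|z|\le\eta\Lambda,\ |t-t_0|\le\Lambda\}$, where $\eta,\Lambda\le1$ and $\rho\le\eta\Lambda\le r_0$. Then on $U\cap\{t=t_0\}$,*
$$|h|\le\sup_{U\cap\{|z|=\eta\Lambda\}}|h|+C\eta^\delta\sup_U\big(|h|+\Lambda^\delta r^{2-\delta}|\Delta h|\big).$$

*Proof.* Let $\langle z\rangle=(|z|^2+\rho^2)^{1/2}$, so that $\langle z\rangle\le Cr$. On any Lagrangian plane in $TZ$, the projection to $TX$ has trace $2$. The mean curvature of $L_0$ is $O_*(\varepsilon^c/r)$. Hence $\Delta|z|^2=4+O(|z|^2)+O_*(\varepsilon^c)$. Since $|\nabla\langle z\rangle|\le1$, for small $r_0$ we get
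$$\Delta\langle z\rangle^\delta\ge\tfrac12\delta^2\langle z\rangle^{\delta-2}\qquad\text{on }|z|\le r_0 .$$
Also $|\Delta t|\le|\nabla\theta||\nabla y|\lesssim\varepsilon^{1+c}/r^2$, and $|\nabla t|^2\ge\frac12$ on $|z|\ge r_0/2$.

Cut off $\langle z\rangle^\delta$ between $|z|=r_0/2$ and $|z|=r_0$, and add a large fixed multiple of $(t-t_0)^2$. On the slab, the result is $O(T^2)$ and has Laplacian at least $r^{\delta-2}/C$. The maximum principle gives (1).

In the setting of (2), we have $\Delta\big((t-t_0)^2/\Lambda^2\big)\le C\Lambda^{-\delta}\langle z\rangle^{\delta-2}$ on $U$. Let $E$ be the last supremum in the statement. By the maximum principle,
$$|h|\le\sup_{U\cap\{|z|=\eta\Lambda\}}|h|+E\,\frac{(t-t_0)^2}{\Lambda^2}+CE\Big((2\eta)^\delta-\frac{\langle z\rangle^\delta}{\Lambda^\delta}\Big).$$
Setting $t=t_0$ gives (2). ∎

Let $|\cdot|_{k,1/2}$ be the Hölder norm on an intrinsic ball of radius $r/C$, rescaled to unit size. Let $\chi_1,\chi_2,\chi_3$ be cutoffs for the three ends, switched on over $2T\le|t|\le2T+1$. For functions of the form $h=h^\circ+\sum\chi_j(\beta_j+\beta_j't)$, and for functions $f$, define
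$$\|h\|_{\mathcal X}=\sup\frac{e^{|t|/T}}R|h^\circ|_{2,1/2}+\sum_j(|\beta_j|+|\beta_j'|),\qquad\|f\|_{\mathcal Y}=\sup\frac{r^2e^{|t|/T}}R|f|_{0,1/2}.$$
The factor $R$ requires $h$ to be very small at the tip. We achieve this by subtracting a harmonic function close to $y$, which is the Hamiltonian that slides the tip along the half-line.

**Lemma 9** (A right inverse). *The operator $\Delta:\mathcal X\to\mathcal Y$ has a linear right inverse $\mathcal P$ with $\|\mathcal P\|\lesssim\varepsilon^{-3\delta}$.*

*Proof.* **Step 1** (A bound without the weight $R$). Put
$$\|h\|_0=\sup e^{|t|/T}|h^\circ|+\sum_j(|\beta_j|+|\beta'_j|),\qquad F_0=\sup r^{2-\delta}e^{|t|/T}|f|.$$
By Lemma 7(2), the rate $1/T$ is smaller than the first non-zero indicial root on each end. So $\Delta:\mathcal X\to\mathcal Y$ is surjective, with three-dimensional kernel [12].

Suppose that $\Delta h=f$, and that $h$ has mean zero on each of the three cross-sections $|t|=3T$. We claim that
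$$\|h\|_0\lesssim F_0.\tag{13}$$
Taking $f=0$ in (13) then shows that every $f$ has exactly one solution normalized in this way.

On an end, let $h^\perp$ be $h$ minus its mean on each cross-section, and let $m(t)=\sup|h^\perp(\cdot,t)|$. Take $|t_0|\ge3T$. On the slab $|t-t_0|\le T$, split $h^\perp$ into a harmonic function and a function with zero boundary values. By Lemma 8(1), the second is at most $CT^2F_0e^{-|t_0|/T}$.

The harmonic part is bounded by $\max m(t_0\pm T)$, and it has mean zero on each cross-section. By separation of variables, its $L^2$ norm on $|t-t_0|\le2$ is at most $Ce^{-\ell/C}\max m(t_0\pm T)$. Now use interior estimates on $|z|\geq\eta$, and Lemma 8(2) with $\Lambda=1$ and $\eta$ small. For any prescribed $\eta'>0$ and all small $\varepsilon$, we obtain
$$m(t_0)\le CT^2F_0e^{-|t_0|/T}+\eta'\max m(t_0\pm T).$$

Put $K_1=\sup_{|t|\le3T}|h|$ and $K_2=\sup_{|t|\ge3T}e^{|t|/T}m(t)$. Both are finite. The last inequality gives $K_2\le CT^2F_0+C\eta'(K_1+K_2)$. Lemma 8(1) and the normalization give $K_1\le K_2+CT^2F_0$. For small $\eta'$, it follows that $K_1+K_2\lesssim F_0$.

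On each end, the mean of $h$ has second derivative $O(F_0e^{-|t|/T})$, and it is bounded by $K_1$ on $2T\le|t|\le3T$. This proves (13).

**Step 2** (A harmonic function). Apply Step 1 to $f=\Delta y$. By Lemma 7(3), we obtain a harmonic function $Y\in\mathcal X$ with
$$\|Y-y\|_0\lesssim\varepsilon^{1+c-\delta},\qquad\|Y\|_0\lesssim\varepsilon .$$
In particular $Y-y=o(\rho)$ for $|t|\le 3T$, so Lemma 7(4) also holds for $Y$. Let $\mathcal H=\operatorname{span}(1,Y)$.

Let $x_\pm$ be the points of the neck with $\xi=0$ and $s=\pm1$. They satisfy $R\le C\rho$, and $Y(x_+)-Y(x_-)=4\sigma\rho+o(\rho)$. Hence
$$\|k\|_0\lesssim|k(x_+)|+|k(x_-)|\qquad\text{for all }k\in\mathcal H.\tag{14}$$
Define $h=\mathcal Pf$ by subtracting from the solution of Step 1 the element of $\mathcal H$ that agrees with it at $x_\pm$. Then $h(x_\pm)=0$ and $\|h\|_0\lesssim\varepsilon^{-\delta}\|f\|_{\mathcal Y}$.

**Step 3** (Decay towards the tip). Put
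$$E(\Lambda)=\min_{k\in\mathcal H}\ \sup_{R\le\Lambda}|h-k|,\qquad F_1=\sup R^{2\delta-1}r^{2-\delta}|f|\lesssim\varepsilon^{-\delta}\|f\|_{\mathcal Y}.$$
We claim that there are $\vartheta\in(0,1/6)$ and $K$ such that, for small $\varepsilon$,
$$E(\vartheta\Lambda)\le\tfrac12\vartheta^{1-\delta}E(\Lambda)+KF_1\Lambda^{1-\delta}\qquad\text{whenever }K\rho\le\Lambda\le\varepsilon^\delta.\tag{15}$$

Fix $\vartheta$, and suppose that (15) fails along a sequence with $K\to\infty$ and $\varepsilon\to0$. Subtract the minimizer and normalize, so that $\sup_{R\le\Lambda}|h|=E(\Lambda)=1$. Then $F_1\Lambda^{1-\delta}\to0$.

By Lemma 7(4), a subsequence converges after rescaling to harmonic functions, bounded by $1$, on two balls with a line removed. A line in $\mathbb R^3$ has zero capacity, so the limits extend harmonically across it. Lemma 7(4) also provides elements of $\mathcal H$ that are uniformly bounded on $\{R\le\Lambda\}$ and converge to the values of the two limits at the centres. Subtract them.

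For each fixed $\eta>0$ we then have
$$|h|\le C_0\vartheta+o(1)\qquad\text{on }\{R\le3\vartheta\Lambda,\ |z|\ge\eta\vartheta\Lambda\},$$
where $C_0$ is universal. Apply Lemma 8(2) at scale $\vartheta\Lambda$, for all $|t_0|\le\vartheta\Lambda$. This gives $E(\vartheta\Lambda)\le C_0\vartheta+C\eta^\delta+o(1)$. If $\vartheta$ was chosen with $C_0\vartheta<\frac12\vartheta^{1-\delta}$, then a small $\eta$ gives a contradiction. This proves (15).

**Step 4** (Conclusion). Enlarge $K$ so that $x_\pm\in\{R\le K\rho\}$. Iterating (15) from $\Lambda=\varepsilon^\delta$ gives
$$E(\Lambda)\le C\Lambda^{1-\delta}\big(F_1+\varepsilon^{-\delta}\|h\|_0\big)\lesssim\varepsilon^{-3\delta}\Lambda\|f\|_{\mathcal Y}\qquad(K\rho\le\Lambda\le\varepsilon^\delta).$$
Since $h(x_\pm)=0$, the minimizer $k$ in $E(\Lambda)$ satisfies $|k(x_\pm)|\le E(\Lambda)$. By (14), $\sup_{R\le\Lambda}|h|\lesssim E(\Lambda)$. Thus $h\lesssim\varepsilon^{-3\delta}R\|f\|_{\mathcal Y}$ for $R\le\varepsilon^\delta$. Step 2 covers the region $R\ge\varepsilon^\delta$. Schauder estimates at scale $r$ finish the proof. ∎

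*Proof of Theorem 2.* Construct a Weinstein neighbourhood of $L_0$ from the normal exponential map, by Moser's method with the radial homotopy. The construction is local along $L_0$. By Lemma 7(1), it gives an immersion of the covectors of length at most $r/C$, with uniform bounds at scale $r$. On the cylindrical ends it is a product.

The angle of the graph of $dh$ has the form $\theta+\Delta h+Q(h)$. Rescaling to unit size gives
$$|Q(h)-Q(h')|_{0,1/2}\le Cr^{-4}\big(|h|_{2,1/2}+|h'|_{2,1/2}\big)|h-h'|_{2,1/2}.$$
On an end, an affine function of $t$ only translates the graph in $\mathbb C$, so it does not contribute to $Q$. Since $R/r^2\lesssim\varepsilon^{-1}$, on the ball $\|h\|_{\mathcal X}\le\varepsilon^{1+c/2}$ we get
$$\|Q(h)-Q(h')\|_{\mathcal Y}\lesssim\varepsilon^{c/2}\|h-h'\|_{\mathcal X}.$$
Lemma 7 gives $\|\theta\|_{\mathcal Y}\le C\varepsilon^{1+c}$. As $3\delta<c/2$, the map $h\mapsto-\mathcal P(\theta+Q(h))$ is a contraction of this ball.

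The graph $L$ of the fixed point is special Lagrangian. By elliptic regularity it is smooth, and it converges exponentially to translates of the three cylinders of Lemma 7(2). Points of $L_0$ move by at most $C\varepsilon^{1+c/2}R/r=o(\rho R/r)$. So $L$ is embedded, by Lemma 7(1).

The cross-section of the positive end is a smooth rational curve in the class $-\alpha_3$, so the triple is irreducible. The three ends of $L$ point in the directions $-\bar\zeta_1,-\bar\zeta_2,-\bar\zeta_3$. The map $w\mapsto-w$ preserves special Lagrangians up to orientation. Applying it, and then Lemma 1, gives the required pair of pants. ∎

## Appendix: density

We identify $H_2(X;\mathbb Z)$ with the K3 lattice $\Gamma=3U\oplus2E_8(-1)$. An *$A_2$-lattice* is a sublattice spanned by a triple.

**Lemma 10.** *The positive 2-planes in $\Gamma\otimes\mathbb R$ that are orthogonal to some $A_2$-lattice are dense among all positive 2-planes.*

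*Proof.* Rational isotropic lines are dense in the null cone. So it suffices to approximate a positive plane $\Pi$ that is orthogonal to a primitive isotropic vector $e\in\Gamma$. All such vectors are equivalent under $O(\Gamma)$ [9, Chapter 14]. Hence there are an independent isotropic $e'\in\Gamma$ orthogonal to $e$, and a triple orthogonal to both.

Choose a non-zero real vector $f=c_1\alpha_1+c_2\alpha_2+c_3e'$ orthogonal to $\Pi$. Then $(c_1,c_2)\ne0$, because $\Pi^\perp$ has signature $(1,19)$ and contains no isotropic plane. Approximate $[c_1:c_2:c_3]$ by an integer point $[m_1:m_2:m_3]$ with $m_1,m_2$ coprime. Choose integers $k_1,k_2$ with $m_1k_1+m_2k_2=m_3$. For each integer $j$, the classes
$$\alpha_1+k_1e'+jm_2e,\qquad\alpha_2+k_2e'-jm_1e$$
span an $A_2$-lattice that contains $f'=m_1\alpha_1+m_2\alpha_2+m_3e'$.

As $j\to\infty$, the real span of this lattice tends to $\langle f',e\rangle$. That plane is as close as we like to $\langle f,e\rangle\subset\Pi^\perp$. So the orthogonal complements of these lattices contain planes arbitrarily close to $\Pi$. ∎

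*Proof of Corollary 1.* Let $\mathcal U$ be a non-empty open set of marked hyperkähler structures, and let finitely many triples be given. For each triple, the locus where its periods are collinear is closed and nowhere dense. Shrink $\mathcal U$ to avoid these loci.

By Lemma 10, $\mathcal U$ contains a structure for which $[\omega_2]$ and $[\omega_3]$ are orthogonal to an $A_2$-lattice. After a small deformation, this lattice contains every integral class orthogonal to both. Let $\alpha_1,\alpha_2$ be its simple roots with respect to $[\omega_1]$. They are irreducible, and their periods are positively proportional. In particular, they define a triple different from the given ones.

By Theorems 1 and 2, the pair of pants for the new triple exists and is unique on a non-empty open subset of $\mathcal U$. Repeating the argument $k$ times proves the first assertion. The second follows from Baire's theorem. ∎
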